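\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\newenvironment{pf}{\proof[\proofname]}{\endproof}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prob}[Th]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\La}{\Lambda}
\newcommand{\D}{\Delta}
\newcommand{\cchar}{\operatorname{char}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\spn}{\operatorname{span}}

\begin{document}

\title[Quotients of sparse polynomials]{Quotients of sparse polynomials and a question\\ of von zur Gathen and Kaltofen}
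\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{sparse polynomials, factorization, Newton polytopes, Minkowski sums, generic initial ideals}
\subjclass[2020]{Primary 13P05, 68W30; Secondary 13P10, 52B20}

\begin{abstract}
Let $f$ be a multivariate polynomial of degree $D$ with $s$ monomials. Von zur Gathen and Kaltofen asked whether the factors of $f$ have quasi-polynomially many monomials. We show that in characteristic zero, if $f=gh$ and every irreducible factor of $h$ has degree at most $\delta$, then $g$ and $h$ have at most $\exp\bigl(O_\delta(\log^{3\delta+5}(2sD))\bigr)$ monomials. This answers the question affirmatively for all polynomials with at most one irreducible factor of unbounded degree; the general case remains open. Earlier bounds were exponential in the degree even for linear $h$, and in characteristic $D$ exponential growth does occur. The proof combines a bound on the number of independent Minkowski summands of the Newton polytope of $f$ with a degeneration of the remaining factors to a power of a generic linear form.
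\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field and let $f\in K[x_1,\dots,x_n]$ be a non-zero polynomial. We write $\|f\|$ for the number of its monomials. When $f$ is stored as a list of terms, its size is governed by $s=\|f\|$ and the total degree $D$, since at most $sD$ variables occur in $f$. A basic problem of computer algebra is to bound the factors of $f$ in the same terms. In 1985 von zur Gathen and Kaltofen \cite{GK} gave a randomized factoring algorithm that is polynomial in the size of the input and the output. They observed that the output can have superpolynomial size, and asked whether it can be more than quasi-polynomial.

The main tool for this question has been the {\it Newton polytope} $P_f$, the convex hull of the exponent vectors of $f$. A factorization $f=gh$ gives a Minkowski decomposition $P_f=P_g+P_h$. Using this, Bhargava, Saraf, and Volkovich \cite{BSV} proved that over any field
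\begin{equation}\label{e:BSV}
\|g\|\leq s^{O(d^2\log n)},
\end{equation}
where $d$ is the largest degree of $f$ in a single variable. When $P_f$ or $P_g$ is symmetric, the exponent was lowered to $O(d^2\log d)$ by Bisht and Saxena \cite{BS}, and the bound to $(d+1)s^{O(d)}$ by Bhargava, Hu, and Shaaban \cite{BHS}. Exact roots and cofactors of multilinear polynomials are treated in \cite{BV,HCQG}. These results are aimed at small degrees. For $d\geq n$ they do not improve on the trivial estimate $\|g\|\leq(d+1)^n$.

Three examples show what can happen in large degree. All logarithms are to base $2$.

\begin{Ex}[\cite{GK}]\label{Ex:GK}
The polynomial $f=\prod_{i=1}^n(x_i^d-1)$ has $2^n$ monomials and is divisible by $h=\prod_{i=1}^n(x_i-1)$. The quotient $g$ has $d^n$ monomials. For $d=2^n$ we get $\log\|g\|=\Theta(\log^2(sD))$, so no bound better than quasi-polynomial is possible.
\end{Ex}

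\begin{Ex}[\cite{BHS}]\label{Ex:BHS}
Let $\cchar K=0$ and let $L_1,\dots,L_m$ be sums of disjoint sets of $m^2$ variables. Let $f=\det(L_i^{a_j})$, where $(a_1,\dots,a_m)=(m^3+m-1,m-2,\dots,1,0)$. It is divisible by $h=\prod_{i<j}(L_i-L_j)$. Here $\log\|f\|=\Theta(m^2\log m)$, while the quotient has $\log\|g\|=\Theta(m^3)$. Thus the exponent in \eqref{e:BSV} has to grow like a power of $d$, even in characteristic zero.
\end{Ex}

\begin{Ex}[cf.\ \cite{BSV}]\label{Ex:p}
Let $\cchar K=p>0$ and $h=x_1+\dots+x_p$. The polynomial
$$f=x_1^p+\dots+x_p^p+x_0h=(h^{p-1}+x_0)\,h$$
has degree $p$ and $2p$ monomials. Its irreducible factor $h^{p-1}+x_0$ has more than $2^{p-1}$ monomials.
\end{Ex}

By the last example, the question must be asked in characteristic zero or in characteristic larger than the degree. Put
\begin{equation}\label{e:Lambda}
\La=\lceil\log(sD)\rceil+3.
\end{equation}

\begin{Prob}[von zur Gathen--Kaltofen]\label{Pr:all}
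Let $\cchar K=0$. Does every factor of $f$ have at most $2^{\La^{O(1)}}$ monomials?
\end{Prob}

In all three examples the dense factor arises from dividing $f$ by linear polynomials. This singles out the following case.

\begin{Prob}\label{Pr:low}
Let $\cchar K=0$ and $f=gh$, where $h$ is a product of any number of polynomials of bounded degree. Does $g$ have at most $2^{\La^{O(1)}}$ monomials?
\end{Prob}

To our knowledge, no subexponential bound was known here even when $h$ is a single linear form. Example~\ref{Ex:p} shows that an argument valid in every characteristic, such as counting lattice points in $P_f$, cannot give one.

\subsection{Our approach and results}\label{S:approach}
We solve Problem~\ref{Pr:low}.

\begin{Th}[Theorem~\ref{T:main}]\label{T:intro}
Let $f=gh$ be a non-zero polynomial over $K$ with at most $s$ monomials and of degree at most $D$. Assume that $\cchar K=0$ or $\cchar K>D+10\La^3$. If every absolutely irreducible factor of $h$ has degree at most $\delta$, then
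$$\max\{\|g\|,\|h\|\}\leq 2^{(6\La)^{3\delta+5}}.$$
\end{Th}

There is no hypothesis on $g$, and none on the coefficients. Theorem~\ref{T:main} also lets each factor of $h$ have arbitrary degree in a few variables of its own. By Example~\ref{Ex:p}, the bound on the characteristic is optimal up to the term $10\La^3$.

It follows that Problem~\ref{Pr:all} has a positive answer for every $f$ with at most one irreducible factor of unbounded degree (Corollary~\ref{C:one}). We do not solve Problem~\ref{Pr:all} when $f$ has two or more such factors; Section~\ref{S:examples} shows where our method stops. Nor do we improve \eqref{e:BSV} for bounded $d$.

One step of the proof resembles the work of Meyer, Soprunov, and Soprunova \cite{MSS} on zeros of sparse polynomials over finite fields. They view a factorization as a Minkowski decomposition and test its subsums against the Minkowski length of the ambient polytope. This shows that only a few summands can be complicated, and each kind of summand is then handled separately. In our setting the number of monomials plays a role similar to that of the Minkowski length. If each summand of a subsum involves a new variable, then the subsum has at most $\log s$ summands (Lemma~\ref{L:Mink}). We use this to find a small set of variables such that, once these are moved into the coefficient field, only a few factors of $h$ remain non-constant. Moreover, each of them is {\it spread}: its leading form survives when a few more variables are set to zero.

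Polytopes do not control division by spread factors, and the new ingredients enter here. If $g$ has many monomials, then it has $2^j$ linearly independent derivatives of order at most $j$, for a large $j$. Multiplying them by $h^{j+1}$ gives combinations of the monomials of $f$ with coefficients of degree at most $j\deg h$. We prove that only a small subspace of these combinations is divisible by $h^{j+1}$. When $h$ is a power of a generic linear form, this follows from a count of initial monomials (Proposition~\ref{P:colon}). We reduce to that case by showing that, on a generic linear subspace, the torus translates of a spread polynomial degenerate to the powers of {\it all} linear forms (Lemma~\ref{L:degenerate}).

Several steps have known relatives. The halving argument in Lemma~\ref{L:Mink} is standard, see \cite{CS,BKRS}. Lemma~\ref{L:shatter} is the usual rank concentration argument, as in \cite{ASS,FGS}. Comparing a space of derivatives with its shifts is the method of Forbes \cite{For}. Part (1) of Proposition~\ref{P:colon} is close to the rank bound of D'Angelo and Lebl \cite{DL} for multiples of powers of the Hermitian norm. Lemma~\ref{L:degenerate} resembles the universality theorems for forms of high rank \cite{KZ}, but it makes no assumption on the rank and uses only rescalings of the variables.

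\subsection{Application to factoring}
Forbes \cite{For} showed how to test, in deterministic quasi-polynomial time, whether a polynomial of bounded degree divides a sparse polynomial. Kumar, Ramanathan, and Saptharishi \cite{KRS} and Dutta, Sinhababu, and Thierauf \cite{DST} find all factors of bounded degree of a sparse polynomial over $\Q$ within such a time bound. These algorithms do not write down the remaining cofactor. Our theorem shows that one can afford to do so.

\begin{Cor}\label{C:alg}
Let $K$ and $f$ be as in Theorem~\ref{T:intro} and fix $\delta$. Given non-constant polynomials $h_1,\dots,h_m$ of degree at most $\delta$ whose product divides $f$, long division lists all terms of $f/(h_1\cdots h_m)$ using $2^{O(\La^{3\delta+5})}$ operations in $K$.
\end{Cor}

\begin{pf}
Divide by the $h_i$ one at a time, using a monomial order. Each step of a long division produces one term of the quotient and costs $O(\|h_i\|)$ operations. We have $m\leq D$ and $\|h_i\|\leq(sD+1)^\delta$, and Theorem~\ref{T:intro} applies to every intermediate quotient.
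\end{pf}

\section{Preliminaries}

\subsection{Supports and Minkowski summands}
The {\it support} $\cA(f)\subset\Z^n$ of a polynomial $f$ is the set of its exponent vectors. The {\it leading form} $f^*$ is its homogeneous component of highest degree. We put $\theta_l=x_l\,\partial/\partial x_l$ and $\theta^J=\prod_{l\in J}\theta_l$ for $J\subseteq\{1,\dots,n\}$. Then
\begin{equation}\label{e:theta}
\theta^Jx^a=a^Jx^a,\quad\text{where } a^J=\prod_{l\in J}a_l .
\end{equation}
In particular, $\cA(\theta^Jf)\subseteq\cA(f)$.

\begin{Lemma}\label{L:Mink}
Let $f\neq0$ be divisible by $h_1\cdots h_N$. Suppose that for each $i$ there is a variable which does not occur in $h_1,\dots,h_{i-1}$ and in whose direction $P_{h_i}$ has positive width. Then $\|f\|\geq 2^N$.
\end{Lemma}

\begin{pf}
We use induction on $N$, the case $N=0$ being trivial. Let $x_l$ be the variable attached to $h_N$. Since $P_{h_N}$ is a Minkowski summand of $P_f$, the highest and the lowest power of $x_l$ in $f$ are different. Their coefficients are non-zero multiples of $h_1\cdots h_{N-1}$, because this product is free of $x_l$. By induction, each of the two coefficients has at least $2^{N-1}$ monomials.
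\end{pf}

\subsection{Moving variables into the field}\label{S:field}
Let $Y$ be a set of variables. We may regard $f$ as a polynomial in the remaining variables over the field $K(Y)$. Let $\|f\|_Y$ be the number of its monomials in this sense. If $\deg f\leq D$, then
\begin{equation}\label{e:absorb}
\|f\|_Y\leq\|f\|\leq (D+1)^{|Y|}\,\|f\|_Y.
\end{equation}

\begin{Def}
A non-constant polynomial $h$ is {\it $\tau$-spread} if, for every set of at most $\tau$ variables, $h^*$ has a monomial which involves none of them.
\end{Def}

If a non-constant $h$ is not $\tau$-spread, then some set of at most $\tau$ variables meets every monomial of $h^*$. Moving this set into the field lowers the degree of $h$.

\subsection{Initial monomials}
Let $\Omega$ be an algebraically closed field and let $S=\Omega[y_1,\dots,y_M]$. We write $S_e$ for the space of forms of degree $e$, and $S_{\leq e}$ for the space of polynomials of degree at most $e$. We use the graded lexicographic order with $y_1>\dots>y_M$. For a finite-dimensional subspace $E\subset S$, let $\ini(E)$ be the set of initial monomials of its non-zero elements. Then $|\ini(E)|=\dim E$.

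A set of monomials is {\it strongly stable} if, together with $y_b\mu$, it contains $y_a\mu$ for all $a<b$. The following result is due to Galligo and to Bayer and Stillman.

\begin{Th}\label{T:gin}
Let $E\subseteq S_{\leq e}$ be a subspace and assume that $\cchar\Omega=0$ or $\cchar\Omega>e$. After a general linear change of the variables, $\ini(E)$ is strongly stable.
\end{Th}

Indeed, for each $i\leq e$ consider the ideal generated by those leading forms of elements of $E$ that have degree $i$. Apply \cite[Th 15.18, 15.20, 15.23]{Eis} to this ideal and look at its component of degree $i$.

We also need initial monomials of the ideal of a finite set.

\begin{Lemma}\label{L:shatter}
Let $A\subseteq\{0,\dots,D\}^n$ and assume that $\cchar K=0$ or $\cchar K>D$. If $|A|>(nD+1)^{j-1}$ for some $j\geq1$, then there is a set $J_0\subseteq\{1,\dots,n\}$ of size $j$ such that the $2^j$ functions $a\mapsto a^J$, for $J\subseteq J_0$, are linearly independent on $A$ over $K$.
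\end{Lemma}

\begin{pf}
The set $A$ embeds in $K^n$. Fix a monomial order on $K[z_1,\dots,z_n]$ and consider the monomials outside the initial ideal of the vanishing ideal of $A$. They form a basis of the space of functions on $A$, and every divisor of such a monomial is again one. Their exponents are at most $D$, since $\prod_{t=0}^D(z_l-t)$ vanishes on $A$. At most $(nD+1)^{j-1}$ monomials with such exponents involve fewer than $j$ variables. Hence some basis monomial involves at least $j$ variables, and we let $J_0$ index $j$ of them.
\end{pf}

\section{Multiples of a power of a generic linear form}

Fix $D\geq1$. For a finite-dimensional subspace $E\subset S$ and $q\in S$ define
$$\cK(E,q)=\{\gamma\in S_{\leq D} : q\gamma\in E\}.$$
This is the kernel of a linear map whose matrix depends polynomially on $q$. Therefore, for fixed $\D$, $b$, and $N$, the set
\begin{equation}\label{e:cone}
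\{q\in S_{\leq\D} : \dim\cK(E,q^b)\geq N\}
\end{equation}
is a {\it closed cone}, meaning that it is Zariski closed and stable under multiplication by non-zero scalars.

The point of part (2) below is that its bound does not grow with $e$, although the dimension of $W\cdot S_{\leq e}$ may be as large as $s\binom{M+e}{e}$.

\begin{Prop}\label{P:colon}
Let $W\subseteq S_{\leq D}$ be a subspace of dimension at most $s$, and let $e\geq 1$.
\begin{enumerate}
\item Assume that $\cchar\Omega=0$ or $\cchar\Omega>D$. If $\cK(W,\ell^e)\neq0$ for every linear form $\ell$, then $s\geq\binom{M+e-1}{e}$.
\item Assume that $\cchar\Omega=0$ or $\cchar\Omega>D+e$. Let $k$ be an integer with $2^k>8s^2$, and suppose that $M\geq\max\{4e,\,2(k+1)\}$. Then there is a linear form $\ell$ such that
$$\dim\cK(W\cdot S_{\leq e},\,\ell^e)\leq\bigl((D+1)(M+1)\bigr)^{k-1}.$$
\end{enumerate}
\end{Prop}

\begin{pf}
(1) By Theorem~\ref{T:gin} we may choose coordinates in which $\ini(W)$ is strongly stable. Taking $\ell=y_M$, we see that $\ini(W)$ contains a monomial of the form $\mu y_M^e$. Hence it contains $\mu\nu$ for all $\binom{M+e-1}{e}$ monomials $\nu$ of degree $e$.

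(2) Put $E=W\cdot S_{\leq e}$, so that $\dim E\leq s\binom{M+e}{e}$. Choose coordinates in which $\ini(E)$ is strongly stable. Let $\ell=y_M$ and $\cK=\cK(E,\ell^e)$. We claim that every $\mu\in\ini(\cK)$ has degree less than $k$ in the variables $y_k,\dots,y_M$.

Suppose not, and write $\mu=\mu_0\mu_1$, where $\mu_1$ is a monomial of degree $k$ in $y_k,\dots,y_M$. We have $\mu_0\mu_1y_M^e\in\ini(E)$. By strong stability, $\ini(E)$ contains $\mu_0\nu_1\nu_2$ for every monomial $\nu_1$ of degree $k$ in $y_1,\dots,y_k$ and every monomial $\nu_2$ of degree $e$ in $y_{k+1},\dots,y_M$. These products are distinct, so
$$s\binom{M+e}{e}\geq\binom{2k-1}{k}\binom{M-k+e-1}{e}.$$
Now use $\binom{2k-1}{k}\geq2^{k-1}$ and the inequality $1-t\geq4^{-t}$, valid for $0\leq t\leq\frac12$. We obtain
$$s\geq 2^{k-1}\prod_{i=1}^e\Bigl(1-\frac{k+1}{M+i}\Bigr)\geq 2^{k-1}\,4^{-e(k+1)/M}\geq 2^{(k-3)/2}.$$
This contradicts $2^k>8s^2$ and proves the claim.

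Thus a monomial in $\ini(\cK)$ is determined by the exponents of $y_1,\dots,y_{k-1}$, each at most $D$, and by a monomial of degree at most $k-1$ in the other variables. There are at most $(D+1)^{k-1}(M+1)^{k-1}$ choices.
\end{pf}

\section{Restrictions to a generic linear subspace}\label{S:generic}

In this section $K$ is algebraically closed. Let $\lambda_{la}$, for $1\leq l\leq n$ and $1\leq a\leq M$, be algebraically independent over $K$, and let $\Omega$ be an algebraic closure of the field they generate over $K$. Consider the linear forms
$$\lambda_l=\lambda_{l1}y_1+\dots+\lambda_{lM}y_M\in S.$$
For $\varphi\in K[x_1,\dots,x_n]$ and $u\in\Omega^n$ put
$$\varphi_u=\varphi(u_1\lambda_1,\dots,u_n\lambda_n)\in S.$$
This is a torus translate of $\varphi$, or a limit of such translates, restricted to a generic $M$-dimensional subspace. The map $\varphi\mapsto\varphi_u$ is a ring homomorphism and does not raise degrees. Note that $\varphi_u$ lies in the span of the polynomials $\lambda^a=\lambda_1^{a_1}\cdots\lambda_n^{a_n}$ for $a\in\cA(\varphi)$, and that this span does not depend on $u$.

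First we check that restriction keeps enough derivatives independent.

\begin{Lemma}\label{L:indep}
Let $g\in K[x_1,\dots,x_n]$ and let $J_0$ be a set of $j<M$ indices. Suppose that the functions $a\mapsto a^J$, for $J\subseteq J_0$, are linearly independent on $\cA(g)$. Then for all $u$ in a dense open subset of $\Omega^n$, the $2^j$ polynomials $(\theta^Jg)_u$, for $J\subseteq J_0$, are linearly independent over $\Omega$.
\end{Lemma}

\begin{pf}
We may assume that $J_0=\{1,\dots,j\}$. Write
$$g=\sum_{a\in A'}x_1^{a_1}\cdots x_j^{a_j}\,g_a(x_{j+1},\dots,x_n),$$
where $A'$ is the projection of $\cA(g)$ to the first $j$ coordinates. Choose $v\in K^{n-j}$ with $g_a(v)\neq0$ for all $a\in A'$. Substitute $x_l=y_l$ for $l\leq j$ and $(x_{j+1},\dots,x_n)=y_{j+1}v$. By \eqref{e:theta}, a combination $\sum_J c_J\theta^Jg$ turns into
$$\sum_{a\in A'}\Bigl(\sum_Jc_Ja^J\Bigr)y_1^{a_1}\cdots y_j^{a_j}\,g_a(y_{j+1}v).$$
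This vanishes only if $\sum_Jc_Ja^J=0$ for all $a\in A'$, that is, only if all $c_J$ are zero.

So the $\theta^Jg$ stay independent under one linear substitution $x_l=\sum_aw_{la}y_a$. Hence some $2^j\times2^j$ minor of their coefficient matrix is a non-zero polynomial over $K$ in the $w_{la}$. Setting $w_{la}=u_l\lambda_{la}$ turns this minor into a polynomial in $u$. It is non-zero at $u=(1,\dots,1)$, because the $\lambda_{la}$ are algebraically independent.
\end{pf}

The next lemma is the link between spread polynomials and Proposition~\ref{P:colon}.

\begin{Lemma}\label{L:degenerate}
Let $h_1,\dots,h_m\in K[x_1,\dots,x_n]$, with $m\geq1$, be $\tau$-spread polynomials of degree at most $\delta$, where $\tau\geq\delta m^2M^\delta$. Put $h=h_1\cdots h_m$ and $\D=\deg h$. Let $\cZ\subseteq S_{\leq\D}$ be a closed cone which contains $h_u$ for all $u$ in a dense subset of $\Omega^n$. Then $\cZ$ contains $\ell^\D$ for every linear form $\ell\in S$.
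\end{Lemma}

\begin{pf}
Since $\cZ$ is closed, it contains $h_u$ for every $u$. For $\varepsilon\neq0$ it therefore contains $\varepsilon^\D h_{u/\varepsilon}$. This expression is a polynomial in $\varepsilon$ whose value at $\varepsilon=0$ is $(h^*)_u$. Hence $(h^*)_u\in\cZ$ for every $u$.

Put $c=mM^\delta$. We choose pairwise disjoint sets of variables $I_1,\dots,I_{c+1}$, each of size at most $m\delta$, such that every $h_i^*$ has a monomial supported in every $I_t$. This can be done one set at a time, because the sets already chosen contain at most $cm\delta\leq\tau$ variables. In particular, $h^*=h_1^*\cdots h_m^*$ does not vanish identically on the coordinate subspace given by $I_t$.

For $0\leq t\leq c+1$ let $X_t\subseteq S_\D$ be the Zariski closure of
$$\{(h^*)_u : u\in\Omega^n\text{ is supported in } I_1\cup\dots\cup I_t\}.$$
Each $X_t$ is irreducible, being the closure of the image of a linear space, and
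$$\{0\}=X_0\subseteq X_1\subseteq\dots\subseteq X_{c+1}\subseteq\cZ.$$
Every $(h^*)_u$ is a product of $m$ forms of degrees $\deg h_1,\dots,\deg h_m$. The tuples of such forms make up a space of dimension at most $mM^\delta=c$. Therefore $\dim X_{c+1}\leq c$, and so $X_t=X_{t+1}$ for some $t\leq c$.

Let $K_t$ be the field generated over $K$ by the $\lambda_{la}$ with $x_l\in I_1\cup\dots\cup I_t$. The variety $X_t$ is the closure of the image of a polynomial map with coefficients in $K_t$, so it is cut out by polynomials with coefficients in $K_t$. Let $\Phi$ be one of them.

Choose $v\in K^n$ supported in $I_{t+1}$ with $h^*(v)\neq0$. Then $(h^*)_v\in X_{t+1}=X_t$, and so $\Phi\bigl((h^*)_v\bigr)=0$. The left hand side is a polynomial over $K_t$ in the $\lambda_{la}$ with $x_l\in I_{t+1}$, and these are algebraically independent over $K_t$. Hence the equation remains true when the forms $\lambda_l$ with $x_l\in I_{t+1}$ are replaced by arbitrary linear forms. Replace all of them by the same form $\ell$. Then $(h^*)_v$ becomes $h^*(v)\ell^\D$. As $\Phi$ was arbitrary, $h^*(v)\ell^\D\in X_t\subseteq\cZ$. Since $h^*(v)\neq0$, the lemma follows.
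\end{pf}

\section{Quotients by products of spread polynomials}

For the next two sections we fix positive integers $s$, $D$, and $\delta$. With $\La$ as in \eqref{e:Lambda}, we put
\begin{equation}\label{e:param}
j=10\La^2-1,\qquad M=40\La^3,\qquad \tau=\delta\La^2M^\delta .
\end{equation}
We assume that
\begin{equation}\label{e:char}
\cchar K=0\quad\text{or}\quad\cchar K>D+10\La^3 .
\end{equation}
Let $f$ be a non-zero polynomial with $\|f\|\leq s$ and $\deg f\leq D$. A variable that does not occur in $f$ does not occur in its factors, so we may always assume that $n\leq sD$. Note that $\La\geq3$ and
\begin{equation}\label{e:sizes}
D+1\leq2^\La,\qquad n+1\leq 2^{\La},\qquad nD+1\leq2^{2\La},\qquad M+1\leq2^{4\La}.
\end{equation}

\begin{Prop}\label{P:spread}
Let $f=gh$ and $h=h_1\cdots h_m$, where $1\leq m\leq\La$ and each $h_i$ is $\tau$-spread of degree at most $\delta$. Then
\begin{enumerate}
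\item $\deg h\leq\log s$;
\item $\|g\|\leq2^{20\La^3}$.
\end{enumerate}
\end{Prop}

\begin{pf}
We may assume that $K$ is algebraically closed, and we use the notation of Section~\ref{S:generic}. By \eqref{e:param}, Lemma~\ref{L:degenerate} applies to $h$. Put $\D=\deg h$ and
$$W=\spn\{\lambda^a : a\in\cA(f)\}\subseteq S_{\leq D}.$$
Then $\dim W\leq s$, and $(\theta^If)_u\in W$ for every $u$ and every set of indices $I$.

(1) We have $h_ug_u=f_u\in W$. Also, $g_u\neq0$ on a dense open set of $u$, since this holds at $u=(1,\dots,1)$. Hence the closed cone $\{q\in S_{\leq\D}:\cK(W,q)\neq0\}$ contains $h_u$ for these $u$. By Lemma~\ref{L:degenerate} it contains all powers $\ell^\D$. Now part (1) of Proposition~\ref{P:colon} gives
$$s\geq\binom{M+\D-1}{\D}\geq2^{\min\{\D,\,M-1\}}.$$
Since $M-1>\log s$, we conclude that $\D\leq\log s$.

(2) Suppose that $\|g\|>2^{20\La^3}$. By \eqref{e:sizes} we have $\|g\|>(nD+1)^{j-1}$. Lemmas~\ref{L:shatter} and~\ref{L:indep} provide a set $J_0$ of size $j$ such that the $2^j$ polynomials
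$$(\theta^Jg)_u\in S_{\leq D},\qquad J\subseteq J_0,$$
are linearly independent for $u$ in a dense open set.

The operators $\theta_l$ do not raise degrees. So the quotient rule and induction on $|I|$ give $\theta^I(1/h)=R_I/h^{|I|+1}$, where $R_I$ is a polynomial of degree at most $\D|I|$. Applying the Leibniz rule to $g=f\cdot(1/h)$, we obtain for $J\subseteq J_0$
\begin{equation}\label{e:Leibniz}
h^{j+1}\,\theta^Jg=\sum_{I\subseteq J}\bigl(\theta^{J\setminus I}f\bigr)\,R_I\,h^{j-|I|}.
\end{equation}
Each $R_Ih^{j-|I|}$ has degree at most $\D j$. Put $e=\D(j+1)$ and $E=W\cdot S_{\leq e}$. Then \eqref{e:Leibniz} shows that $(\theta^Jg)_u\in\cK(E,h_u^{j+1})$. Consequently the closed cone
$$\cZ=\{q\in S_{\leq\D} : \dim\cK(E,q^{j+1})\geq2^j\}$$
contains $h_u$ for $u$ in a dense open set. By Lemma~\ref{L:degenerate} it contains all powers $\ell^\D$. In other words,
\begin{equation}\label{e:large}
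\dim\cK(E,\ell^e)\geq2^j\quad\text{for every linear form }\ell .
\end{equation}

We now apply part (2) of Proposition~\ref{P:colon} with $k=2\La$. We have $2^k\geq64s^2$ and $M\geq2(k+1)$. By part (1) above, $e\leq10\La^3$. Thus $M\geq4e$, and the condition on the characteristic follows from \eqref{e:char}. Using \eqref{e:sizes}, we find a linear form $\ell$ with
$$\dim\cK(E,\ell^e)\leq\bigl((D+1)(M+1)\bigr)^{2\La-1}\leq2^{5\La(2\La-1)}<2^j .$$
This contradicts \eqref{e:large}.
\end{pf}

\section{Quotients by arbitrary products of bounded degree}

We now remove the restrictions on the number of factors and on their leading forms. Say that a polynomial has {\it type $(r,\delta)$} if it has degree at most $\delta$ after some set of at most $r$ variables is moved into the coefficient field. Type $(0,\delta)$ simply means degree at most $\delta$.

Given a set of variables $Y$, we call a polynomial {\it scalar} if it lies in $K[Y]$. We call it {\it good} if over $K(Y)$ it is $\tau$-spread and has degree at most $\delta$. In all other cases we call it {\it bad}.

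\begin{Lemma}\label{L:Y}
Let $h_1\cdots h_N$ divide $f$, where each $h_i$ is irreducible, is not a monomial, and has type $(r,\delta)$. Then there is a set $Y$ of at most $\La^2(r+\delta\tau)$ variables for which no $h_i$ is bad and fewer than $\La$ of the $h_i$ are good.
\end{Lemma}

\begin{pf}
Repeated factors are counted as different members of the list. For {\it every} $Y$, fewer than $\La$ of the $h_i$ are good. Otherwise we could apply part (1) of Proposition~\ref{P:spread} over $K(Y)$ to a product of $\La$ good factors and get $\La\leq\log s$.

We start with $Y=\varnothing$ and with no factor marked. While there is a bad factor, we select one and mark it, choosing an already marked factor whenever one of those is bad. We then enlarge $Y$ as follows.
\begin{itemize}
\item If the selected factor has degree greater than $\delta$ over $K(Y)$, we add at most $r$ variables to $Y$ so that its degree becomes at most $\delta$.
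\item Otherwise it is not $\tau$-spread, and we add at most $\tau$ variables to $Y$ so that its degree drops, see Section~\ref{S:field}.
\end{itemize}
Degrees never increase as $Y$ grows. Hence the process stops, and each marked factor contributes at most $r+\delta\tau$ variables. It remains to show that at most $\La^2$ factors get marked.

When a factor is marked for the first time, every previously marked factor is scalar or good, and fewer than $\La$ of them are good. We may therefore give the new factor one of $\La$ colors, different from the colors of the marked factors that are good at this moment.

Consider the factors of one color, in the order in which they were marked. When one of them, say $h_i$, was marked, all its predecessors of this color were scalar and $h_i$ was not. So $h_i$ involves a variable $x_l$ which occurs in none of these predecessors. As $h_i$ is irreducible and is not a monomial, it is not divisible by $x_l$. Hence $P_{h_i}$ has positive width in the direction of $x_l$. By Lemma~\ref{L:Mink}, each color is used at most $\log s\leq\La$ times.
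\end{pf}

\begin{Th}\label{T:main}
Assume \eqref{e:char}. Let $f=gh$ be a non-zero polynomial with $\|f\|\leq s$ and $\deg f\leq D$. If every absolutely irreducible factor of $h$ has type $(r,\delta)$, then
$$\log\max\{\|g\|,\|h\|\}\leq r\La^3+(6\La)^{3\delta+5}.$$
\end{Th}

\begin{pf}
We may assume that $K$ is algebraically closed. Dividing $f$ and $h$ by a monomial changes neither $\|f\|$ nor $\|h\|$, so we may also assume that no variable divides $h$. Apply Lemma~\ref{L:Y} to the irreducible factors of $h$. Over $K(Y)$ we get $h=\kappa h'$, where $\kappa$ is a non-zero scalar and $h'$ is a product of fewer than $\La$ good factors.

If $h'=1$, then $\|g\|_Y=\|f\|_Y\leq s$ and $\|h\|_Y=1$. Otherwise, Proposition~\ref{P:spread} applies over $K(Y)$ to the factorization $f=(\kappa g)h'$. It gives
$$\|g\|_Y\leq2^{20\La^3}\quad\text{and}\quad\|h\|_Y\leq(n+1)^{\log s}\leq2^{\La^2}.$$
In both cases, \eqref{e:absorb} and \eqref{e:sizes} imply
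\begin{align*}
\log\max\{\|g\|,\|h\|\}&\leq\La|Y|+20\La^3\\
&\leq r\La^3+\delta^2\,40^\delta\La^{3\delta+5}+20\La^3 .
\end{align*}
Since $\delta^2\,40^\delta+20\leq6^{3\delta+5}$, the theorem follows.
\end{pf}

Theorem~\ref{T:intro} is the case $r=0$. We also obtain the announced case of Problem~\ref{Pr:all}.

\begin{Cor}\label{C:one}
Assume \eqref{e:char}. Suppose that at most one irreducible factor of $f$, counted with multiplicity, has degree greater than $\delta$. Then every divisor of $f$ has at most $2^{(6\La)^{3\delta+5}}$ monomials.
\end{Cor}

\begin{pf}
In any factorization $f=f_1f_2$, one of the two factors is a product of polynomials of degree at most $\delta$. Let it play the role of $h$ in Theorem~\ref{T:main}.
\end{pf}

\section{Examples and limits of the method}\label{S:examples}

We close with two examples. The first locates the step at which the characteristic matters.

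\begin{Ex}
In Example~\ref{Ex:p} we have $\La=O(\log p)$, and the linear form $h$ is $(p-1)$-spread. For large $p$ it is therefore $\tau$-spread with $\delta=1$, and yet the bound in part (2) of Proposition~\ref{P:spread} fails. Lemma~\ref{L:degenerate} holds in every characteristic. What breaks down is Proposition~\ref{P:colon}: the space $W=\spn\{y_1^p,\dots,y_M^p\}$ has dimension only $M$ and contains $\ell^p$ for every linear form $\ell$.
\end{Ex}

The second example shows that the factor $M^\delta$ in Lemma~\ref{L:degenerate} has the right order of growth for fixed $\delta$.

\begin{Ex}
Let $\cchar K=0$ and $h=x_1^\delta+\dots+x_n^\delta$. This polynomial is $(n-1)$-spread. The space $\cZ=\spn\{\lambda_1^\delta,\dots,\lambda_n^\delta\}$ is a closed cone which contains every $h_u$. Since the $\delta$-th powers of linear forms span $S_\delta$, the cone $\cZ$ contains all of them only if
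$$n\geq\binom{M+\delta-1}{\delta}.$$
\end{Ex}

Our use of Proposition~\ref{P:colon} requires $M>\log s$. Once $\delta>\log s$, the binomial coefficient above exceeds $s$, and the bound of Theorem~\ref{T:main} is no better than the trivial one. A solution of Problem~\ref{Pr:all} along these lines would thus need a bound for $\dim\cK(E,h_u^{j+1})$ that does not pass through powers of linear forms.

\end{document}
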